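\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\red}{\mathrm{r}}
\newcommand{\as}{\mathrm{as}}

\title[Crossed products without a Rokhlin property]{Comparison, stable rank,
and real rank for crossed products without a Rokhlin property}
\author{Claude}
\date{Autonomous unpublished manuscript}
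\subjclass[2020]{Primary 46L55; Secondary 46L05, 46L35, 46L54.}

\begin{document}

\begin{abstract}
Let $A$ be a unital pure C*-algebra whose quasitraces are traces, and let an
exact discrete group act on $A$ with simple reduced crossed product. We prove
that the crossed product is pure. It has strict comparison by traces and stable
rank one if $A$ has an invariant tracial state, and it is purely infinite
otherwise. We also determine when it has real rank zero. No Rokhlin property,
amenability, nuclearity, or condition on the trace simplex is assumed.

In particular, in the theorem of Osaka and Phillips on crossed products by
$\Z$, outerness of the action already gives stable rank one and comparison of
projections. Real rank zero then holds exactly when traces on the crossed
product are determined by their restrictions to~$A$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

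The purpose of this paper is to remove the Rokhlin hypothesis from a theorem of
Osaka and Phillips. They considered three properties of a stably finite simple
unital C*-algebra: real rank zero, stable rank one, and determination of the
order on projections by traces. They proved in~\cite{OP} that these pass
together to the crossed product by an automorphism with the tracial Rokhlin
property. We show that two of the three conclusions require only simplicity of
the crossed product, and that $\Z$ can be replaced by any exact group.

Here is what we prove. Let $A$ be a unital C*-algebra which is pure
(Definition~\ref{D:pure}) and whose normalized $2$-quasitraces are traces. It
need not be simple, separable, or exact. Let $\alpha$ be an action of an exact
discrete group $G$ on $A$ such that $B = C^*_{\red} (G, A, \alpha)$ is simple.
Then $B$ is pure. If $A$ has an invariant tracial state, then $B$ has strict
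comparison by traces and stable rank one, and otherwise $B$ is purely infinite
(Theorem~\ref{T:main}). If moreover $A$ has real rank zero and tracial states on
$B$ are determined by their restrictions to $A$, then $B$ has real rank zero.
For torsion free abelian groups this condition on traces is also necessary
(Theorem~\ref{T:rr}). The infinite dimensional algebras of~\cite{OP} satisfy our
hypotheses, and the theorem of~\cite{OP} is a special case of
Corollary~\ref{C:OP}.

In this generality there are no towers, and $A$ may have no tracially nontrivial
central sequences. Our starting point is instead an idea of Haagerup and
Thorbj{\o}rnsen~\cite{HT}: a rectangular random matrix is bounded below, and
this converts an inequality between traces into a subequivalence. Their random
matrices lie in a separate tensor factor. We have no such factor, and we build a
substitute out of small increments in the tracial ultrapower of~$A$, in the
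spirit of Popa's local quantization and free independence
theorems~\cite{Po1, Po2}. There are three difficulties. One choice of increments
must work for all traces at once. The increments do not commute with the
coefficients, and the action may become inner in some tracial representations.
Finally, the result must be a norm limit of elements with finite Fourier
support. This last property allows us, using exactness, to move the error term
into $A$, where comparison is available. Separating a problem into a tracial
part and a small error in this way goes back to Matui and Sato~\cite{MS}.

Earlier extensions of~\cite{OP} to nonnuclear algebras keep a condition of
Rokhlin type. Archey~\cite{Ar} treated finite groups and Wang~\cite{Wa} treated
amenable groups. For versions without projections, see~\cite{HO, AGJP, FW}.
Elliott, Li, Niu, and Wang~\cite{ELNW} use a weak Rokhlin property, and allow
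certain coefficient algebras without strict comparison. The closest work to ours
is that of Archey, Buck, Mohammadkarimi, Phillips, and Seth~\cite{ABMPS}. With no
assumption on quasitraces, they prove pureness for automorphisms of $C (X, D)$
lying over minimal homeomorphisms, and for compact group actions with properties
of Rokhlin type.

For simple separable unital nuclear $\mathcal{Z}$-stable algebras, equivariant
$\mathcal{Z}$-stability has recently been obtained with no Rokhlin condition,
for amenable groups in the stably finite case in~\cite{OA1} and for amenable
actions in~\cite{Ga}. See~\cite{GGNV, GGKNV} for earlier results on
$\mathcal{Z}$-stability and pure infiniteness of such crossed products. That
conclusion is stronger than ours, but it is not available in our setting.
Selflessness gives comparison for various special nonnuclear crossed
products~\cite{FKOP, Be}, and Robert~\cite{Rb2} uses Popa's theorem to deduce
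selflessness from comparison when there is a unique trace. Selflessness for
families of traces is studied in~\cite{SF, SW}. To our knowledge, our theorem is
new for outer actions of $\Z$ and of finite groups, even on the algebras
of~\cite{OP}. We have not been able to treat nonexact groups in the presence of
an invariant trace; Remark~\ref{R:exact} explains the obstacle.

Section~\ref{S:pure} compares elements of $A$ inside the crossed product.
Section~\ref{S:sym} constructs the increments, and Section~\ref{S:clt} proves a
central limit theorem for them. Sections~\ref{S:cmp}, \ref{S:sr},
and~\ref{S:rr} deal with comparison, stable rank, and real rank. Examples are in
Section~\ref{S:ex}.

\section{Pure algebras and invariant traces}\label{S:pure}

After fixing terminology, we show that elements of $A$ are compared in the
crossed product by the invariant traces.

\begin{ntn}
Let $A$ be a nonzero unital C*-algebra. We write $T (A)$ for its tracial state
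space and $\Aff (T (A))$ for the real continuous affine functions on it. Traces
are extended to $(A \otimes \cK)_+$ as usual. Cuntz subequivalence is written
$\precsim$, and $[a]$ is the class of $a$ in the Cuntz semigroup $\Cu (A)$. We
write $x \ll [a]$ if $x \leq [(a - \ep)_+]$ for some $\ep > 0$, and call $[a]$
full if $a$ is full. Let $f_{\ep}$ be $0$ on $[0, \ep / 2]$, be $1$ on
$[\ep, \infty)$, and be linear in between. The rank of $a$, or of $[a]$, is
$d_{\tau} (a) = \sup_{\ep} \tau (f_{\ep} (a))$.
\end{ntn}

Two standard facts will be used often.
\begin{itemize}
\item[(F1)] If $s \leq t$ are selfadjoint, then $s_+ \precsim t_+$. If
$a, b \geq 0$, then $a + b \precsim a \oplus b$.
\item[(F2)] The functions $\tau \mapsto \tau (f_{\delta} (b))$ are continuous. So
if $F$ is continuous and $F (\tau) < d_{\tau} (b)$ on a closed subset of
$T (A)$, then $F (\tau) < \tau (f_{\delta} (b))$ there for all small $\delta$.
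\end{itemize}

\begin{dfn}\label{D:pure}
The algebra $A$ is \emph{pure} if $\Cu (A)$ is almost unperforated and almost
divisible. The first condition says that $(k + 1) x \leq k y$ implies
$x \leq y$. The second says that for $x' \ll x$ and $k \geq 1$ there is $z$ with
$k z \leq x$ and $x' \leq (k + 1) z$. We say that $A$ has \emph{comparison by
traces} if $x \leq y$ whenever $y$ is full and $d_{\tau} (x) < d_{\tau} (y)$ for
all $\tau \in T (A)$. We allow $T (A) = \varnothing$.
\end{dfn}

A pure algebra whose normalized $2$-quasitraces are traces has comparison by
traces (Paragraph~3.4 of~\cite{APTV}). By~\cite{Hg}, this covers all exact pure
algebras. Conversely, comparison by traces forces normalized $2$-quasitraces to
be traces (Theorem~3.6 of~\cite{NR}). Thiel~\cite{Th} has recently shown that an
infinite dimensional simple unital algebra with comparison by traces is
automatically pure, but our proofs do not use this.

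\begin{lem}\label{L:OPpure}
Let $A$ be an infinite dimensional simple unital C*-algebra with real rank zero,
over which the order on projections is determined by traces. Then $A$ is pure
and has comparison by traces.
\end{lem}

\begin{proof}
Each element of $\Cu (A)$ is the supremum of an increasing sequence of classes
of projections, and $[p] \ll [p]$ for every projection~$p$. Comparison by traces
therefore follows from the hypothesis and compactness of $T (A)$. If
$(k + 1) x \leq k y$ and $0 \neq [p] \leq x$, there is a projection $q$ with
$[q] \leq y$ and $(k + 1) [p] \leq k [q]$. Then $\tau (p) < \tau (q)$ for all
$\tau$, so $[p] \leq y$. Hence $x \leq y$. Almost divisibility need only be
checked on projections, where it is Lemma~2.3 of~\cite{OP}.
\end{proof}

\begin{lem}\label{L:rank}
Let $A$ be unital and pure, let $a \in A$ be a positive contraction, and let
$\ep > 0$.
\begin{itemize}
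\item[(1)] There is $z \in \Cu (A)$ with $2 z \leq [a]$ and
$\tau (a) - \ep < 2 d_{\tau} (z) \leq \tau (a)$ for all $\tau \in T (A)$. If $a$
is invertible, then $z$ can be taken to be full.
\item[(2)] There is a contraction $v \in \overline{a A a}$ with $v^2 = 0$ such
that $q = v^* v + v v^*$ satisfies
$\tau (a) - \ep < \tau (q^2) \leq d_{\tau} (q) \leq \tau (a)$ for all
$\tau \in T (A)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Take $n > \max (2, 3 / \ep)$ and put $a_k = (a - k / n)_+$. For
$1 \leq k < n$ choose $z_k$ with $2 n z_k \leq [a_k]$ and
$[a_{k + 1}] \leq (2 n + 1) z_k$. Put $z = \sum_k z_k$. Then
$n (2 z) \leq (n - 1) [a]$, so $2 z \leq [a]$. Since
$\tau (a) = \int_0^1 d_{\tau} ((a - t)_+) \, d t$, comparison with Riemann sums
gives
\[
\frac{2 n}{2 n + 1} \Big( \tau (a) - \frac{2}{n} \Big)
 \leq 2 d_{\tau} (z) \leq \tau (a).
\]
If $a$ is invertible and $n$ is large, then $a_2$ is invertible and $z_1$ is full.

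(2) Write $z = [c]$. By~(F2) there is $\delta > 0$ with
$\tau (a) - \ep < 2 \tau (f_{2 \delta} (c))$ for all $\tau$. Put
$e = f_{\delta} (c)$, so that $e^2 \geq f_{2 \delta} (c)$. Since
$c \oplus c \precsim a$, there is $r$ with
$r^* r = (c - \delta / 2)_+ \otimes 1_2$ and $r r^* \in \overline{a A a}$. Its
polar decomposition gives a trace preserving isomorphism between the hereditary
subalgebras generated by $r^* r$ and $r r^*$. Let $v$ be the image of
$e^{1/2} \otimes e_{1, 2}$. Then $q$ is the image of $e \oplus e$.
\end{proof}

Every strictly positive $F \in \Aff (T (A))$ is a uniform limit of functions
$\tau \mapsto \tau (y)$ with $y \in A$ positive and invertible. By part~(1), it
is therefore a uniform limit of ranks of full elements of $\Cu (A)$.

\begin{ntn}\label{N:B}
From now on, $A$ is a nonzero unital pure C*-algebra, $\alpha$ is an action of a
discrete group $G$ on $A$, and $B = C^*_{\red} (G, A, \alpha)$. The canonical
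unitaries are $u_g$, and $E \colon B \to A$ is the canonical expectation. The
set of invariant tracial states is $T (A)^G$. Restriction maps $T (B)$ onto
$T (A)^G$, with right inverse $\tau \mapsto \tau \circ E$. The action is
\emph{minimal} if $A$ has no nontrivial invariant ideals. This holds whenever
$A$ or $B$ is simple.
\end{ntn}

For amenable groups, versions of the next result are in Proposition~2.4
of~\cite{OP} and in~\cite{GGNV}. We replace F{\o}lner averaging by transport in
small steps.

\begin{prp}\label{P:dyn}
Suppose that $A$ has comparison by traces and $\alpha$ is minimal. Let
$c, c' \in (A \otimes \cK)_+$, with $c' \neq 0$, satisfy
$d_{\tau} (c) < d_{\tau} (c')$ for all $\tau \in T (A)^G$. Then $c \precsim c'$
over~$B$.
\end{prp}

\begin{proof}
The map $\iota \colon \Cu (A) \to \Cu (B)$ satisfies
$\iota \circ \alpha_g = \iota$. Fix $\ep > 0$. By~(F2) and compactness, there are
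$\delta > 0$ and $k \geq 2$ such that $f_{\delta} (c') \neq 0$ and
$\tau (f_{\ep} (c)) < \frac{k - 1}{k + 1} \tau (f_{\delta} (c'))$ on $T (A)^G$.
Choose $z$ with $k z \leq [c']$ and $[f_{\delta} (c')] \leq (k + 1) z$, and choose
$0 \neq z' \ll z$. By minimality, a sum of finitely many translates of $z'$, say
$m$ of them, is full. Choose $z_1$ with $m z_1 \leq z$ and $z' \leq (m + 1) z_1$.
The sum $z_2$ of the corresponding translates of $z_1$ is full, and
$\iota (z_2) \leq \iota (z)$. So $y = (k - 1) z + z_2$ is full and
$\iota (y) \leq \iota [c']$. It suffices to prove
$\iota [(c - \ep)_+] \leq \iota (y)$, and this is immediate if
$T (A) = \varnothing$.

Otherwise choose $\eta > 0$ with $d_{\tau} (z_2) \geq 2 \eta$ on $T (A)$, and put
\[
F (\tau) = \tau (f_{\ep} (c)) + \eta, \qquad
F' (\tau) = \tfrac{k - 1}{k + 1} \tau (f_{\delta} (c')) + \eta.
\]
Write $(g H) (\tau) = H (\tau \circ \alpha_g)$. There are $g_1, \ldots, g_q \in G$
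and $H_1, \ldots, H_q \in \Aff (T (A))$ such that
\[
F' - F > \sum_{i = 1}^q (g_i H_i - H_i) \quad \text{on all of } T (A).
\]
Indeed, if not, the Hahn--Banach theorem gives a state on $\Aff (T (A))$ which
vanishes on all $g H - H$ and is nonpositive on $F' - F$. This is an invariant
tracial state at which $F' \leq F$, a contradiction. Adding constants, we may
assume that $H_i > 0$.

Put $F_j = F + (j / n) (F' - F)$ for $0 \leq j \leq n$, where $n$ is so large that
all the functions $R_j = F_j - \frac{1}{n} \sum_i H_i$ are strictly positive.
Choose $\theta \in (0, \eta)$ such that
\[
R_j + \frac{1}{n} \sum_i g_i H_i + (2 q + 4) \theta < F_{j + 1}
\qquad (0 \leq j < n).
\]
Choose full $x_j, r_j, t_i \in \Cu (A)$ whose ranks differ by less than $\theta$
from $F_j$, $R_j + (q + 2) \theta$, and $H_i / n$, respectively. Comparison in $A$
gives
\[
[(c - \ep)_+] \leq x_0, \qquad x_j \leq r_j + \sum_i t_i, \qquad
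r_j + \sum_i \alpha_{g_i} (t_i) \leq x_{j + 1}, \qquad x_n \leq y.
\]
Applying $\iota$ joins these into a single chain of inequalities.
\end{proof}

\section{Partitions and symmetries}\label{S:sym}

In this section and the next we assume $T (A)^G \neq \varnothing$. Neither
exactness nor minimality is needed. We construct symmetries which behave like
independent random signs for all traces simultaneously.

\begin{ntn}\label{N:up}
For a tracial state $\tau$, put $\| y \|_{p, \tau} = \tau (| y |^p)^{1 / p}$. Let
$\omega$ be a free ultrafilter on a countable set. Let $B^{\omega}$ be the
quotient of $\ell^{\infty} (B)$ by the ideal of those $(y_i)$ with
$\lim_{\omega} \sup_{\tau \in T (B)} \| y_i \|_{2, \tau} = 0$. Let $\cM_{\omega}$
be the image of $\ell^{\infty} (A)$, and put
\[
\cN_{\omega} = \overline{\mathrm{span}} \{ m u_g \colon m \in \cM_{\omega},
 \ g \in G \} \subset B^{\omega}.
\]
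We do not distinguish elements of $B$ from their images in $\cN_{\omega}$. A
\emph{limit trace} is one of the form $(y_i) \mapsto \lim_{\omega} \tau_i (y_i)$
with $\tau_i \in T (B)$. The weak* closure $X_{\omega}$ of the set of limit traces
is a compact convex faithful family of traces. Put
$\| y \|_p = \sup_{\tau \in X_{\omega}} \| y \|_{p, \tau}$. We now fix $\omega$ on
$\N$, and write $\cM$, $\cN$, $X$ for the associated objects.
\end{ntn}

We use saturation in the following form (Lemma~3.1 of~\cite{KR}). Consider
countably many conditions $\| \Psi (x) \|_2 \leq r$ on a contraction $x \in \cM$,
where each $\Psi$ is a *-polynomial with coefficients in $\cN$. If every finite
set of them has arbitrarily good approximate solutions, then they have a common
exact solution.

Results like the following are known; see~\cite{FL, Ln, EHSSTW}. We give a short
proof which does not need simplicity.

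\begin{lem}\label{L:rr0}
The algebra $\cM$ has real rank zero, and every nonzero corner $p \cM p$ contains
a unital copy of $M_2$.
\end{lem}

\begin{proof}
Let $a, b \in \cM$ be orthogonal positive contractions. Lift them to orthogonal
positive contractions, and apply Lemma~\ref{L:rank}(2) in each coordinate. We get
$v \in \cM$ with $v^2 = 0$ such that $q = v^* v + v v^*$ is a projection,
$q b = 0$, and $\tau (q) = \tau (a)$ for all $\tau \in X$. For $a = p$ and
$b = 1 - p$ this forces $q = p$, which proves the second statement.

In general, put $p_0 = 0$ and $p_{k + 1} = p_k + q_k$, where $q_k$ is obtained in
this way from the pair $(1 - p_k) a (1 - p_k)$ and $b + p_k$. The $p_k$ are
increasing projections orthogonal to $b$. The numbers
$\tau (q_k) = \tau (a (1 - p_k))$ decrease and have sum at most~$1$, so
$\| (1 - p_k) a \|_2^2 \leq 1 / (k + 1)$. Saturation gives a projection $p$ with
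$p a = a$ and $p b = 0$. Then $a - b + \ep (2 p - 1)$ is invertible for all
$\ep > 0$. Every selfadjoint contraction has the form $a - b$.
\end{proof}

\begin{dfn}
For $\tau \in X$, let $E_{\tau}$ be the trace preserving conditional expectation
from $\pi_{\tau} (\cN)''$ onto $\pi_{\tau} (\cM)' \cap \pi_{\tau} (\cN)''$. For
$y \in \cN$ put
\[
\nu (y) = \sup_{\tau \in X} \| E_{\tau} (y) \|_{2, \tau},
\]
and call $y$ \emph{null} if $\nu (y) = 0$. For a matrix, $\nu$ is the maximum over
the entries.

A \emph{partition} $P$ is a finite family of projections in $\cM$ with sum~$1$.
We also write $P (y) = \sum_{p \in P} p y p$. For a unital matrix subalgebra
$Q \subset \cM$, put $E_Q (y) = \int_{U (Q)} v y v^* \, d v$.
\end{dfn}

The null elements form a closed selfadjoint subspace on which every $\tau \in X$
vanishes. It contains $m y - y m$ for $m \in \cM$ and $y \in \cN$. It is invariant
under $\Ad (u_g)$, because $u_g$ normalizes $\cM$. The maps $P$ and $E_Q$ are
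conditional expectations, and act as orthogonal projections on each
$L^2 (\cN, \tau)$. They are averages of conjugations by unitaries of $\cM$, so
$E_{\tau} \circ P = E_{\tau} \circ E_Q = E_{\tau}$.

\begin{lem}\label{L:center}
Let $p \in \cM$ be a projection and let $Y \subset \cN$ be separable. There is a
selfadjoint $h \in \cM$ with $h^2 = p$ such that $y h y'$ is null for all
$y, y' \in Y$.
\end{lem}

\begin{proof}
We first make an observation. Given a projection $e \in \cM$, a finite set
$F \subset \cM$, and $\ep > 0$, there is a selfadjoint $h \in \cM$ with
\begin{equation}\label{E:fair}
h^2 = e \quad \text{and} \quad | \tau (h m) | \leq \ep
\quad (m \in F, \ \tau \in X).
\end{equation}
We may assume that the elements of $F$ are selfadjoint. Use real rank zero to
approximately diagonalize the compression of the first one to $e$. Do the same
for the compressions of the second to the resulting projections, and continue.
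This gives $e = \sum_i e_i$ with each $e_i m e_i$ within $\ep$ of a multiple of
$e_i$. By Lemma~\ref{L:rr0}, write $e_i = e_i' + e_i''$ with $e_i' \sim e_i''$.
Then $h = \sum_i (e_i' - e_i'')$ works.

The set $Y$ lies in the closed span of countably many monomials $m u_g$ with
$m \in \cM$. Moreover, $m u_g h y'$ is null if and only if $h y' m u_g$ is null.
So it suffices to make $h y$ null for all $y$ in a countable set of monomials of
norm at most~$1$.

By Lemma~\ref{L:rr0}, applied under $p$ and $1 - p$, there are unital subalgebras
$Q_1 \subset Q_2 \subset \cdots$ of $\cM$ commuting with $p$, with
$Q_k \cong M_{2^k}$ and with nested diagonals. If $f$ is a minimal projection of
$Q_k$ and $y \in f \cN$, a computation with matrix units gives
\begin{equation}\label{E:small}
\| E_{Q_k} (y) \|_{2, \tau}^2 = 2^{- k} \| f y f \|_{2, \tau}^2
 \leq 2^{- k} \| y \|_{2, \tau}^2.
\end{equation}
Fix $n$ and finitely many of our monomials. Let $e_1, \ldots, e_{2^n}$ be the
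minimal diagonal projections of $Q_n$. We choose selfadjoint $h_i$ with
$h_i^2 = p e_i$, one after another. For $j < i$ and $k \leq n$ we have
\[
\tau \big( E_{Q_k} (h_j y)^* E_{Q_k} (h_i y) \big)
 = \tau \big( h_i \, y E_{Q_k} (h_j y)^* \big).
\]
Here $y E_{Q_k} (h_j y)^* \in \cM$, because $y$ and $E_{Q_k} (h_j y)$ lie in the
same set $\cM u_g$. By~(\ref{E:fair}), we can make all these inner products as
small as we like, uniformly in $\tau$. By~(\ref{E:small}),
$\sum_i \| E_{Q_k} (h_i y) \|_{2, \tau}^2 \leq 2^{- k}$. So $h = \sum_i h_i$
approximately satisfies $\| E_{Q_k} (h y) \|_2^2 \leq 2^{- k}$ for $k \leq n$.

Saturation now gives a selfadjoint $h$ with $h^2 = p$ which satisfies this
inequality for all $k$ and all our monomials. Then $\nu (h y)^2 \leq 2^{- k}$ for
all~$k$.
\end{proof}

A \emph{symmetry} is a selfadjoint unitary.

\begin{lem}\label{L:signs}
Let $Y \subset \cN$ be a separable C*-subalgebra containing a partition $P$, and
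let $r \in \N$. There are commuting symmetries $h_1, \ldots, h_r \in \cM$, which
commute with the members of $P$, such that the elements
\[
y_0 h_j y_1, \qquad y_0 h_i y h_j y_1 \quad (i \neq j), \qquad
y_0 h_j (y - P (y)) h_j y_1
\]
are null for all $y_0, y, y_1 \in Y$.
\end{lem}

\begin{proof}
Suppose $r = 1$. Apply Lemma~\ref{L:center} to the projections $p \in P$ in turn,
obtaining elements $h_p$, and each time enlarge the algebra $Y$ by the element
just chosen. Put $h = \sum_p h_p$. Then
$h (y - P (y)) h = \sum_{p \neq q} h_p y h_q$. In each summand, the factor chosen
later occurs exactly once, so the required elements are null.

In general, obtain $h_j$ by applying this case to
$C^* (Y, h_1, \ldots, h_{j - 1})$ and the partition $P'$ generated by $P$ and the
spectral projections of $h_1, \ldots, h_{j - 1}$. The last assertion holds because
$P' (y - P (y)) = 0$.
\end{proof}

For one trace, the next lemma is a form of Popa's local quantization~\cite{Po1}.
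Averaging over several partitions makes it uniform in the trace.

\begin{lem}\label{L:quant}
Let $F \subset \cN$ be finite and let $\ep > 0$. There are partitions
$P^{(1)}, \ldots, P^{(K)}$ such that
\[
\frac{1}{K} \sum_{k = 1}^K \| P^{(k)} (y) \|_{2, \tau} < \nu (y) + \ep
\qquad (y \in F, \ \tau \in X).
\]
\end{lem}

\begin{proof}
First fix $\tau \in X$ and $\delta > 0$. Regard $F$ as a vector $\zeta$ in the
Hilbert space $L^2 (\cN, \tau)^F$. Choose a unital matrix subalgebra
$Q \cong M_D$ of $\cM$ for which $\| E_Q (\zeta) \|^2$ is within $\delta^2$ of its
infimum over all unital matrix subalgebras. Enlarging $Q$, we may take $D$ as
large as we like. Put $\zeta_1 = E_Q (\zeta)$ and $\cM_0 = Q' \cap \cM$. The algebra
$\cM_0$ is isomorphic to a corner of $\cM$.

For every unital copy $Q_1$ of $M_2$ in $\cM_0$ we have
$\| \zeta_1 - E_{Q_1} (\zeta_1) \| \leq \delta$, by the choice of $Q$. So
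$\| [v, \zeta_1] \| \leq 2 \delta$ for $v \in U (Q_1)$. Let $s \in \cM_0$ be a
symmetry. Lemma~\ref{L:rr0} gives anticommuting symmetries $s_1, s_2 \in \cM_0$
which commute with $s$. Each of the pairs $(s_1, s_2)$ and $(s s_1, s_2)$ generates
a unital copy of $M_2$, so $\| [s, \zeta_1] \| \leq 4 \delta$. By real rank zero,
selfadjoint contractions are limits of convex combinations of symmetries. Hence
$\| [v, \zeta_1] \| \leq 8 \delta$ for all $v \in U (\cM_0)$.

The element of least norm in the closed convex hull of these vectors
$v \zeta_1 v^*$ commutes with $\cM_0$ and $Q$, hence with $\cM$. Therefore
$\| \zeta_1 - E_{\tau} (\zeta) \| \leq 8 \delta$. For $v \in U (Q)$, let $P_v$ be the
conjugate by $v$ of the diagonal partition of $Q$. The second moment formula for a
random rank one projection gives
$\int P_v \, d v = (\mathrm{id} + D E_Q) / (D + 1)$. So for some $v$,
\[
\| P_v (\zeta) \|^2 \leq \frac{\| \zeta \|^2}{D + 1} + \| \zeta_1 \|^2
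 \leq \frac{\| \zeta \|^2}{D + 1} + \| E_{\tau} (\zeta) \|^2 + 64 \delta^2.
\]

Now let $c > \sum_{y \in F} \nu (y)^2$. The functions
$\tau \mapsto \sum_{y \in F} \| P (y) \|_{2, \tau}^2$ are continuous and affine on
$X$, and at each point one of them is less than $c$. By the Hahn--Banach theorem,
some convex combination of them is less than $c$ everywhere. Taking rational
coefficients and allowing repetitions, we obtain
\begin{equation}\label{E:minimax}
\frac{1}{K} \sum_{k = 1}^K \sum_{y \in F} \| P^{(k)} (y) \|_{2, \tau}^2 < c
\qquad (\tau \in X).
\end{equation}

Apply~(\ref{E:minimax}) first to each singleton $\{ y \} \subset F$. The average
$y'$ of the resulting elements $P^{(k)} (y)$ can be made to satisfy
$\| y' \|_2 < \nu (y) + \ep / 2$, and $y - y'$ is null. Then
apply~(\ref{E:minimax}) to $\{ y - y' \colon y \in F \}$ with $c = \ep^2 / 4$. These
last partitions have the required property.
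\end{proof}

\section{A central limit theorem}\label{S:clt}

We now add up many small increments to obtain a matrix with a Marchenko--Pastur
distribution and prescribed coefficients from~$B$.

\begin{dfn}\label{D:system}
Let $1 \leq n \leq m$ and put $\gamma = n / m$. A \emph{packet} consists of a finite
family of columns $w \in M_{m, 1} (B)$ and a finite family of rows
$z \in M_{1, n} (B)$ such that $\sum_w w^* w$ and $\sum_z z z^*$ are the same
invertible element $\rho$ of $B$. Its \emph{source} is $\sum_z z^* z \in M_n (B)$, and
its \emph{range} is $\sum_w w w^* \in M_m (B)$. A \emph{balanced system} is a finite
collection of packets whose sources add up to $1_n$ and whose ranges add up to
$\gamma 1_m$.
\end{dfn}

Given a balanced system, list all pairs consisting of a column and a row from the
same packet as $(w_j, z_j)$, for $1 \leq j \leq r$. Let $\rho_j$ be the element
$\rho$ of that packet. For a partition $P$, put
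$k_j = k_j (P) = P (\rho_j)^{- 1/2}$. Summing first within each packet, we get
\begin{equation}\label{E:bal}
\sum_j z_j^* k_j P (w_j^* w_j) k_j z_j = 1_n, \qquad
\sum_j w_j k_j P (z_j z_j^*) k_j w_j^* = \gamma 1_m.
\end{equation}

Our sums will be bounded in every $p$-norm, but not in operator norm. Two lemmas
deal with this. In this section, traces on matrix algebras are normalized.

\begin{lem}\label{L:burk}
Let $S$ and $H$ be selfadjoint, let $\tau$ be a tracial state, and let $p \geq 2$ be
an integer. If $\tau (H S^{2 p - 1}) = 0$, then
$\| S + H \|_{2 p, \tau}^2 \leq \| S \|_{2 p, \tau}^2 + 4^p \| H \|_{2 p, \tau}^2$.
\end{lem}

\begin{proof}
Let $s$ and $h$ be the two norms on the right. The terms of $(S + H)^{2 p}$ which are
linear in $H$ have trace zero. H\"older's inequality, applied to the others, gives
\[
\tau ((S + H)^{2 p}) \leq s^{2 p} + 4^p (s^{2 p - 2} h^2 + h^{2 p})
 \leq (s^2 + 4^p h^2)^p. \qedhere
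\]
\end{proof}

Let $\Omega$ be the ultrafilter on $\N^2$ with
$\lim_{\Omega} = \lim_{L \to \omega} \lim_{i \to \omega}$. For a sequence $y = (y_L)$
in $\cN$, put $\| y \|_{\as} = \sup_{p \in \N} \lim_{L \to \omega} \| y_L \|_p$.

\begin{lem}\label{L:limit}
The sequences with $\| y \|_{\as} < \infty$ form a *-algebra. There is a
*-homomorphism $y \mapsto y_{\infty}$ from it to $B^{\Omega}$, which is the canonical
map on constant sequences from $B$, such that:
\begin{itemize}
\item[(1)] $\| y_{\infty} \| \leq \| y \|_{\as}$, and $y_{\infty} \in \cM_{\Omega}$ if all
$y_L$ are in $\cM$.
\item[(2)] For each limit trace $\tau$ on $B^{\Omega}$ there are $\tau_L \in X$ with
$\tau (y_{\infty}) = \lim_{\omega} \tau_L (y_L)$ for all $y$.
\end{itemize}
\end{lem}

\begin{proof}
By H\"older's inequality these sequences form a *-algebra, in which those with
$\| y \|_{\as} = 0$ form an ideal. For a norm bounded sequence, define $y_{\infty}$ by
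choosing uniformly bounded representatives of the $y_L$. This gives a *-homomorphism
which satisfies~(2) and vanishes when $\| y \|_{\as} = 0$.

In general, let $C > \| y \|_{\as}$ and put $y_L' = y_L \varphi (| y_L |)$, where
$\varphi (t) = C / \max (t, C)$. Then $\| y_L' \| \leq C$ and
$| y_L - y_L' | = (| y_L | - C)_+$. Since $(t - C)_+^p \leq C^{p - q} t^q$ for
$q \geq p$, letting $q \to \infty$ shows that $\| y - y' \|_{\as} = 0$. Put
$y_{\infty} = y'_{\infty}$. All the assertions follow.
\end{proof}

Define Chebyshev polynomials by
$\sum_{b \geq 0} \Phi_b (t) \lambda^b = (1 - t \lambda + \lambda^2)^{- 1}$. The proof
below uses a discrete form of the fact that they give martingales for free Brownian
motion~\cite{Bi}.

\begin{thm}\label{T:clt}
Let a balanced system be given, and let $B_0 \subset B$ be a separable unital
C*-subalgebra containing its entries. There are $s_1, \ldots, s_r \in \cN_{\Omega}$ such
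that, with
\[
x = \sum_j w_j s_j z_j \in M_{m, n} (\cN_{\Omega}) \quad \text{and} \quad
\xi = \gamma^{- 1/2} (x^* x - 1 - \gamma),
\]
the following hold for all $\tau \in X_{\Omega}$.
\begin{itemize}
\item[(1)] $\| \xi \| \leq 2$. In particular, $x^* x \geq (1 - \sqrt{\gamma})^2$.
\item[(2)] $\tau (y \Phi_b (\xi)) = (- \sqrt{\gamma})^b \tau (y)$ for $y \in M_n (B_0)$
and $b \geq 0$.
\item[(3)] For $y, y' \in B_0$, we have
$\tau (y s_i^* y' s_j) = \tau (y s_i y' s_j^*) = 0$ if $i \neq j$, and
$\tau (y s_j^* \rho_j s_j) = \tau (y s_j \rho_j s_j^*) = \tau (y)$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Step 1: Schemes.}
To show that $s_j$ lies in $\cN_{\Omega}$, and not merely in $B^{\Omega}$, we run the
construction for countably many sets of coefficients at once.

The spectra of the elements $P (\rho_j)$ lie in a fixed compact subset of
$(0, \infty)$. So for each $q \in \N$ there are a real polynomial $\varphi_{j, q}$ and a
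selfadjoint $\rho_{j, q} \in B$ with finite Fourier support such that
$k_{j, q} (P) = \varphi_{j, q} (P (\rho_{j, q}))$ satisfies
$\| k_j (P) - k_{j, q} (P) \| \leq 1 / q$ for all $P$. There is a finite set
$F_{j, q} \subset G$, independent of $P$, with
$k_{j, q} (P) \in \sum_{g \in F_{j, q}} \cM u_g$. Enlarge $B_0$ to contain all the
$\rho_{j, q}$.

A \emph{scheme} consists of sizes $n \leq m$, columns $w_j$, rows $z_j$, and functions
$\kappa_j$ of a partition. We use the following ones.
\begin{itemize}
\item The \emph{main scheme} is the given system, with $\kappa_j = k_j$.
\item An \emph{auxiliary scheme} has $m = n = 1$, has $w_j = z_j = 1$ for one index $j$,
and has all data zero for the other indices. Its coefficient is one of the unitaries
$\kappa_j (P) = \kappa \pm \sqrt{- 1} \, (1 - \kappa^2)^{1/2}$. Here $\kappa$ is the
selfadjoint contraction $\| \rho_j^{- 1} \|^{- 1/2} k_j (P)$, or else
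$q (k_j (P) - k_{j, q} (P))$ for a fixed~$q$.
\end{itemize}
Enumerate these schemes. In each of them, $\kappa_j (P)$ lies in $C^* (B_0, P)$, commutes
with the members of $P$, and is bounded independently of~$P$.

For a scheme, put $d = n + m$, $\gamma = n / m$, and
\[
\Theta = \begin{pmatrix} 1_n & 0 \\ 0 & \gamma 1_m \end{pmatrix}, \qquad
W_j = \begin{pmatrix} 0 \\ w_j \end{pmatrix}, \qquad
Z_j = \begin{pmatrix} z_j^* \\ 0 \end{pmatrix}.
\]
Let $\cV$ be the set of all the columns $W_j$ and $Z_j$.

\smallskip
\emph{Step 2: The construction.}
Fix $L \in \N$. We construct a finite sequence of steps $t$, divided into consecutive
blocks $I_1, \ldots, I_L$. Step $t$ has a partition $P_t$, symmetries
$h_{t, 1}, \ldots, h_{t, r}$, and a weight $\delta_t > 0$, with
$\sum_{t \in I_l} \delta_t^2 = 1$ for each $l$. These data are common to all schemes. For
each scheme they determine selfadjoint elements of $M_d (\cN)$:
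\[
H_t = \sum_j \big( W_j \kappa_j (P_t) h_{t, j} Z_j^*
   + Z_j h_{t, j} \kappa_j (P_t)^* W_j^* \big),
\]
\[
D_l = \sum_{t \in I_l} \delta_t H_t, \qquad S_l = L^{- 1/2} (D_1 + \cdots + D_l).
\]
Define $U_{l, b} \in M_d (\cN)$ by the formal power series
\[
\Gamma_l = \Big( 1 - \lambda S_l + \lambda^2 \frac{l}{L} \Theta \Big)^{- 1}
 = \sum_{b \geq 0} U_{l, b} \lambda^b.
\]
Thus $U_{l, 0} = 1$, and $U_{0, b} = 0$ for $b \geq 1$.

Suppose that the blocks before $I_l$ have been constructed. Apply Lemma~\ref{L:quant},
with $\ep = 1 / L$, to the elements $v^* U_{l - 1, b} v'$ for the first $L$ schemes, for
$1 \leq b \leq L$, and for $v, v' \in \cV$. We get partitions $P^{(1)}, \ldots, P^{(K)}$.
The block $I_l$ consists of $K$ consecutive runs of $L$ steps, each step having weight
$(K L)^{- 1/2}$.

At the first step of run $k$, put $P_t = P^{(k)}$. Once $P_t$ is given, obtain the
$h_{t, j}$ from Lemma~\ref{L:signs}, with $Y$ generated by $B_0$, $P_t$, and all earlier
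partitions and symmetries. Let $P_t^+$ be the partition generated by $P_t$ and the
spectral projections of the $h_{t, j}$. Within a run, put $P_{t + 1} = P_t^+$.

\smallskip
\emph{Step 3: Estimates for one block.}
Fix a scheme, and let $L$ be so large that it is among the first $L$. Constants may depend
on the scheme, but never on $L$, $l$, or $\tau \in X$.

Each $H_t$, multiplied on both sides by matrices over the algebra generated by $B_0$ and
the earlier steps, is null. Since the $H_t$ are uniformly bounded, Lemma~\ref{L:burk} shows
that $\| D_l \|_p$ and $\| S_l \|_p$ are bounded for each $p$. Hence so is
$\| U_{l, b} \|_p$ for each $b$ and $p$.

Along a run, the maps $P_t$ are decreasing orthogonal projections on $L^2 (\cN, \tau)$. So
the sum over the run of $\| P_t (y) - P_t^+ (y) \|_{2, \tau}^2$ is at most $\| y \|^2$.
Since $h_{t, j}$ commutes with $P_t^+ (y)$, the Cauchy--Schwarz inequality gives
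\begin{equation}\label{E:meta}
\sum_{t \in I_l} \delta_t^2 \, \| [h_{t, j}, P_t (y)] \|_{2, \tau}
 \leq 2 L^{- 1/2} \| y \| \qquad (y \in \cN).
\end{equation}

For $y \in M_d (\cN)$, put
\begin{align*}
\eta_t (y) = \sum_j \big( & W \kappa h P (Z^* y Z) h \kappa^* W^*
 + Z h \kappa^* P (W^* y W) \kappa h Z^* \\
& + W \kappa h P (Z^* y W) \kappa h Z^*
 + Z h \kappa^* P (W^* y Z) h \kappa^* W^* \big),
\end{align*}
where $W, Z, \kappa, h, P$ stand for $W_j, Z_j, \kappa_j (P_t), h_{t, j}, P_t$. Put
$\bar{\eta}_l = \sum_{t \in I_l} \delta_t^2 \eta_t$. If $y_0, y, y_1$ are matrices over the
algebra generated by $B_0$ and the blocks before $I_l$, then
\begin{equation}\label{E:null}
y_0 D_l y_1 \quad \text{and} \quad y_0 \big( D_l y D_l - \bar{\eta}_l (y) \big) y_1
\quad \text{are null.}
\end{equation}
Indeed, in a term involving two different steps, the later symmetry occurs only once.
Lemma~\ref{L:signs} disposes of these terms, and also allows us to replace $H_t y H_t$ by
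$\eta_t (y)$.

Since $Z_j^* W_j = 0$, only the first two summands contribute to $\eta_t (1)$. For an
auxiliary scheme, $\eta_t (1) = \Theta$. For the main scheme, (\ref{E:bal}) shows that
deleting the symmetries from $\eta_t (1)$ gives $\Theta$. Expanding the inverse square root
in a power series gives $\| [h, k_j (P)] \|_{2, \tau} \leq C \| [h, P (\rho_j)] \|_{2, \tau}$.
So (\ref{E:meta}), applied to $z_j z_j^*$, $w_j^* w_j$, and $\rho_j$, yields
\begin{equation}\label{E:var}
\| \bar{\eta}_l (1) - \Theta \|_2 \leq C L^{- 1/2}.
\end{equation}
Finally, $\| P_t (y) \|_{2, \tau} \leq \| P^{(k)} (y) \|_{2, \tau}$ throughout run $k$. The
choice of the $P^{(k)}$ therefore gives, for $1 \leq b \leq L$,
\begin{equation}\label{E:free}
\| \bar{\eta}_l (U_{l - 1, b}) \|_2
 \leq C \Big( \max_{v, v' \in \cV} \nu (v^* U_{l - 1, b} v') + \frac{1}{L} \Big).
\end{equation}

\smallskip
\emph{Step 4: The induction.}
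We claim that for every $b \geq 1$ and all $y_0, y_1 \in M_d (B_0)$,
\begin{equation}\label{E:claim}
\lim_{L \to \infty} \, \max_{0 \leq l \leq L} \nu (y_0 U_{l, b} y_1) = 0.
\end{equation}
Assume this in all positive degrees less than $b$. Write $\Gamma = \Gamma_{l - 1}$ and
$R = \lambda L^{- 1/2} D_l - \lambda^2 L^{- 1} \Theta$. Then
$\Gamma_l = \Gamma + \Gamma R \Gamma + \Gamma R \Gamma R \Gamma + \cdots$, so
\[
\Gamma_l - \Gamma = \lambda L^{- 1/2} \Gamma D_l \Gamma
 + \lambda^2 L^{- 1} \Gamma (D_l \Gamma D_l - \Theta) \Gamma + O (L^{- 3/2}).
\]
The error estimate holds for each coefficient in the norm $\| \cdot \|_1$, by the bounds in
Step~3 and H\"older's inequality.

Put $\Xi_0 = \bar{\eta}_l (1) - \Theta$, and put $\Xi_c = \bar{\eta}_l (U_{l - 1, c})$ for
$c \geq 1$. By~(\ref{E:null}), up to a null element $y_0 (U_{l, b} - U_{l - 1, b}) y_1$ equals
\[
\frac{1}{L} \sum_{b_1 + c + b_2 = b - 2}
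 y_0 U_{l - 1, b_1} \Xi_c U_{l - 1, b_2} y_1 + O (L^{- 3/2}).
\]
By (\ref{E:var}), (\ref{E:free}), and the induction hypothesis, $\| \Xi_c \|_2 \to 0$ uniformly
in $l$ for $c \leq b - 2$. So this expression has $1$-norm $o (1 / L)$, uniformly in $l$.
Summing over the blocks gives $\| E_{\tau} (y_0 U_{l, b} y_1) \|_{1, \tau} \to 0$, uniformly in
$l$ and $\tau$, where $E_{\tau}$ acts entrywise. The $4$-norms of these elements are bounded.
The inequality $\| y \|_{2, \tau} \leq \| y \|_{1, \tau}^{1/3} \| y \|_{4, \tau}^{2/3}$ now
proves~(\ref{E:claim}).

\smallskip
\emph{Step 5: Moments.}
Write $S_L = \left( \begin{smallmatrix} 0 & x_L^* \\ x_L & 0 \end{smallmatrix} \right)$ and
$\xi_L = \gamma^{- 1/2} (x_L^* x_L - 1 - \gamma)$. With $\mu = \sqrt{\gamma} \lambda^2$, the
upper left corner of $\Gamma_L$ is
\[
\Big( 1 + \lambda^2 - \frac{\lambda^2 x_L^* x_L}{1 + \gamma \lambda^2} \Big)^{- 1}
 = (1 + \sqrt{\gamma} \mu) (1 - \xi_L \mu + \mu^2)^{- 1}.
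\]
So for $b \geq 1$, the element $\Phi_b (\xi_L) + \sqrt{\gamma} \Phi_{b - 1} (\xi_L)$ is a corner
of $\gamma^{- b / 2} U_{L, 2 b}$. By~(\ref{E:claim}) and induction on $b$,
\begin{equation}\label{E:mom}
\lim_{L \to \infty} \, \sup_{\tau \in X}
 \big| \tau (y \Phi_b (\xi_L)) - (- \sqrt{\gamma})^b \tau (y) \big| = 0
\qquad (y \in M_n (B_0)).
\end{equation}
The recursion $t \Phi_b = \Phi_{b + 1} + \Phi_{b - 1}$, with $\Phi_{- 1} = 0$, shows that
$t^{2 p}$ is a combination of the $\Phi_b$ with nonnegative coefficients whose sum is at most
$2^{2 p}$. As $\gamma \leq 1$, we obtain
\begin{equation}\label{E:norm}
\limsup_{L \to \infty} \| \xi_L \|_{2 p} \leq 2 \qquad (p \in \N).
\end{equation}
In particular, $\| (x_L) \|_{\as} \leq 2$ for every auxiliary scheme.

\smallskip
\emph{Step 6: The limit.}
Put
\[
s_{j, L} = L^{- 1/2} \sum_t \delta_t k_j (P_t) h_{t, j},
\]
and define $s_{j, q, L}$ in the same way using $k_{j, q}$. Averaging the two auxiliary schemes
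which belong to the same contraction $\kappa$ gives
\[
\| (s_{j, L}) \|_{\as} \leq 2 \| \rho_j^{- 1} \|^{1/2}, \qquad
\| (s_{j, L} - s_{j, q, L}) \|_{\as} \leq 2 / q.
\]
Lemma~\ref{L:limit} thus provides limits $s_j, s_{j, q} \in B^{\Omega}$ with
$\| s_j - s_{j, q} \| \leq 2 / q$.

Write $s_{j, q, L} = \sum_{g \in F_{j, q}} m_{g, L} u_g$ with $m_{g, L} \in \cM$. If
$\tau = \lim_{\omega} \tau_i$ is a limit trace, so is $\sigma = \lim_{\omega} \tau_i \circ E$. It
agrees with $\tau$ on $\cM$ and vanishes on $\cM u_g$ for $g \neq 1$. The $\sigma$-preserving
expectation onto $\pi_{\sigma} (\cM)''$ therefore sends $s_{j, q, L} u_g^*$ to $m_{g, L}$. It
follows that $\| m_{g, L} \|_p \leq \| s_{j, q, L} \|_p$. By Lemma~\ref{L:limit}(1),
$s_{j, q} \in \sum_{g \in F_{j, q}} \cM_{\Omega} u_g$. Hence $s_j \in \cN_{\Omega}$.

For the main scheme, $x_L = \sum_j w_j s_{j, L} z_j$. So (1) and~(2) follow from (\ref{E:norm}),
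(\ref{E:mom}), and Lemma~\ref{L:limit}(2).

For~(3), expand the corresponding expressions in the $s_{j, L}$. By Lemma~\ref{L:signs}, terms
involving two different steps or two different indices have trace zero. In the remaining terms,
$\rho_j$ can be replaced by $P_t (\rho_j)$. We are left with convex combinations, with weights
$\delta_t^2 / L$, of the numbers
\[
\tau (y h k P (\rho_j) k h) = \tau (y), \quad \text{respectively} \quad
\tau (y k h P (\rho_j) h k),
\]
where $h = h_{t, j}$, $k = k_j (P_t)$, and $P = P_t$. By~(\ref{E:meta}), the second combination is
$\tau (y) + O (L^{- 1/2})$.
\end{proof}

\section{Traces and comparison in crossed products}\label{S:cmp}

We prove here that $B$ has comparison by traces when $A$ does, $G$ is exact, and $\alpha$ is
minimal. We first obtain comparison in $\cN_{\Omega}$, and then return to~$B$. The first lemma
belongs to the theory of Cuntz and Pedersen; see~\cite{CP, Rb1}.

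\begin{lem}\label{L:CP}
Let $b \in B_+$ be full, and let $e \in B_+$ satisfy $\tau (e) < d_{\tau} (b)$ for all
$\tau \in T (B)$. There are $y_1, \ldots, y_q \in \overline{b B}$ with $\sum_i y_i^* y_i = e$ and
$\| \sum_i y_i y_i^* \| < 1$.
\end{lem}

\begin{proof}
For small $\delta > 0$ the hypothesis holds for $e + \delta$. A solution for $e + \delta$,
multiplied on the right by $e^{1/2} (e + \delta)^{- 1/2}$, is a solution for $e$. So assume that
$e$ is invertible. By fullness, there are finitely many $v_s \in \overline{b B}$ with
$\sum_s v_s^* v_s = 1$.

Suppose the conclusion fails. The sums $\sum_i y_i y_i^*$, with $y_i \in \overline{b B}$ and
$\sum_i y_i^* y_i = e$, form a nonempty convex set. By the Hahn--Banach theorem, some state $\psi$
is at least $1$ on this set. For positive invertible $a$, put
\begin{align*}
\sigma (a) & = \inf \Big\{ \psi \Big( \sum_i y_i y_i^* \Big) \colon
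   y_i \in \overline{b B}, \ \sum_i y_i^* y_i = a \Big\} \\
 & = \inf \Big\{ \psi \Big( \sum_i t_i a t_i^* \Big) \colon
   t_i \in \overline{b B}, \ \sum_i t_i^* t_i = 1 \Big\}.
\end{align*}
The first formula shows that $\sigma$ is subadditive and unitarily invariant. The second shows that
it is superadditive and positively homogeneous. So $\sigma$ extends to a positive trace on $B$, and
$\sigma (e) \geq 1$.

The family consisting of $f_{\ep} (b)^{1/2}$ and the $\theta^{1/2} v_s$ shows that
$\sigma (f_{\ep} (b) + \theta) \leq 1 + \theta \| \sum_s v_s v_s^* \|$ for all $\theta > 0$. Hence
$d_{\sigma} (b) \leq 1 \leq \sigma (e)$. Normalizing $\sigma$ gives a contradiction.
\end{proof}

\begin{prp}\label{P:up}
Suppose $T (A)^G \neq \varnothing$. Let $a, b \in B_+$, with $b$ full, satisfy
$d_{\tau} (a) < d_{\tau} (b)$ for all $\tau \in T (B)$. Then $a \precsim b$ in $\cN_{\Omega}$.
\end{prp}

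\begin{proof}
Fix $\ep > 0$, put $e = f_{\ep} (a)$, and take $y_1, \ldots, y_q$ from Lemma~\ref{L:CP}. Choose
finitely many $v_s \in \overline{b B}$ with $\sum_s v_s^* v_s = 1$. Choose $\theta \in (0, 1 / q)$ so
small that
\[
R = \sum_i y_i y_i^* + q \theta \sum_s v_s v_s^*
\]
has norm less than~$1$. Choose $n \geq 3$ such that $\gamma = n / (n + 1) > \| R \|$. Put $m = n + 1$
and $\beta = n - 1 - \gamma - q \theta > 0$.

For $y \in B$, let $c_1 (y)$ be the column with first entry $y$ and other entries zero. Let $c_* (y)$
be the family of $m - 1$ columns having $(m - 1)^{- 1/2} y$ in one of the positions $2, \ldots, m$ and
zeros elsewhere. Define rows $r_1 (y)$ and $r_* (y)$ in the same way, with $n$ in place of $m$.
Consider the following packets. There is one of each of the first two kinds for every $i$, and in each
of those $s$ takes all its values.
\[
\renewcommand{\arraystretch}{1.3}
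\begin{array}{l|l|l}
\text{columns} & \text{rows} & \rho \\ \hline
c_1 (y_i), \ c_1 (\theta^{1/2} v_s) & r_1 (| y_i |), \ r_* (\theta^{1/2})
  & y_i^* y_i + \theta \\
c_* ((y_i^* y_i + \theta)^{1/2}) & r_* (y_i^*), \ r_* (\theta^{1/2} v_s^*)
  & y_i^* y_i + \theta \\
c_1 ((\gamma - R)^{1/2}) & r_* ((\gamma - R)^{1/2}) & \gamma - R \\
c_* ((1 - e + \beta)^{1/2}) & r_1 ((1 - e)^{1/2}), \ r_* (\beta^{1/2}) & 1 - e + \beta
\end{array}
\]
The sum of the sources is diagonal. Its first entry is $e + (1 - e) = 1$, and its other entries are
$(q \theta + \gamma + \beta) / (n - 1) = 1$. The sum of the ranges is also diagonal. Its first entry is
$R + (\gamma - R) = \gamma$, and its other entries are $(1 + q \theta + \beta) / (m - 1) = \gamma$. So
the system is balanced.

Let $x$ be given by Theorem~\ref{T:clt}. Let $\zeta$ be the column of length $n$ with first entry
$(a - \ep)_+^{1/2}$ and other entries zero. Since $(1 - e) (a - \ep)_+ = 0$, only packets of the first
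kind contribute to $x \zeta$. Hence all entries of $x \zeta$ vanish except the first, say $t$, and
$t \in \overline{b \cN_{\Omega}}$. Therefore
\[
(1 - \sqrt{\gamma})^2 (a - \ep)_+ \leq \zeta^* x^* x \zeta = t^* t \sim t t^* \precsim b.
\]
Since $\gamma < 1$ and $\ep$ is arbitrary, the result follows.
\end{proof}

Exactness of $G$ means that the reduced crossed product preserves short exact sequences~\cite{KW}. The
next lemma is the only place where we use it.

\begin{lem}\label{L:down}
Suppose that $G$ is exact and $T (A)^G \neq \varnothing$. Let $a, b \in B_+$ satisfy $a \precsim b$ in
$\cN_{\Omega}$, and let $\theta, \delta > 0$. There are $x \in B$ and $c \in A_+$ such that
\[
a \leq x^* b x + c + \theta \quad \text{and} \quad \tau (c) < \delta \quad (\tau \in T (A)^G).
\]
\end{lem}

\begin{proof}
Put $D = \ell^{\infty} (\N^2, A)$, and let $J$ be the kernel of $D \to \cM_{\Omega}$. The coordinate
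evaluations induce homomorphisms $C^*_{\red} (G, D) \to B$, and together these give a surjection
$\pi \colon C^*_{\red} (G, D) \to \cN_{\Omega}$.

Suppose $\pi (y) = 0$. Using the traces $\tau \circ E$, we see that the canonical expectation of
$y^* y$ lies in $J$. So $y$ has image zero in $C^*_{\red} (G, D / J)$. By exactness,
$y \in C^*_{\red} (G, J)$.

Consequently there are $x \in C^*_{\red} (G, D)$, a finite set $F \subset G$, and
$j = \sum_{g \in F} j_g u_g$ with $j_g \in J$, such that $\| a - x^* b x - j \| < \theta / 2$. We have
\[
\frac{j + j^*}{2} \leq \frac{\theta}{2} + \frac{j j^*}{2 \theta}
 \leq \frac{\theta}{2} + c, \qquad \text{where} \quad
c = \frac{\mathrm{card} (F)}{2 \theta} \sum_{g \in F} j_g j_g^* \in J.
\]
Thus $a \leq x^* b x + c + \theta$. Evaluate at a coordinate at which all invariant traces of $c$ are
less than~$\delta$.
\end{proof}

When there are no invariant traces, the following lemma takes the place of the central limit theorem.

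\begin{lem}\label{L:fill}
If $b \in B_+$ is full, then there is a nonzero $c \in A_+$ with $c \precsim b$ in~$B$.
\end{lem}

\begin{proof}
Choose $v_1, \ldots, v_q \in B$ with $\sum_i v_i^* b v_i = 1$. Let $\varphi$ be a pure state of $A$, with
support projection $p \in A^{**} \subset B^{**}$. By Kadison's transitivity theorem, $A p = A^{**} p$ is
the Hilbert space of the associated irreducible representation. It is infinite dimensional, because
almost divisibility of $[1]$ rules out finite dimensional representations.

For $\xi, \zeta \in A p$ and $y \in A u_g$, the element $\xi^* y \zeta$ lies in
$p A^{**} (u_g p u_g^*) u_g$. This space has dimension at most one, as $p$ and $u_g p u_g^*$ are minimal
projections of $A^{**}$. Let $(\xi_k)$ be an orthonormal sequence in $A p$. Approximation by finite sums
now shows two things for every $y \in B$. The sequence $(\xi_k^* y \xi_k)$ has a norm convergent
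subsequence. Also, for fixed $i$, both $\xi_i^* y \xi_k$ and $\xi_k^* y \xi_i$ tend to zero in norm.

Passing to a subsequence, we may therefore assume that
\[
\| \xi_i^* v_i^* b v_j \xi_j - \delta_{i, j} \, \xi_1^* v_i^* b v_i \xi_1 \| < \frac{1}{2 q^2}
\qquad (1 \leq i, j \leq q).
\]
Write $\xi_i = a_i p$ with $a_i \in A$, and put $x = \sum_i v_i a_i$. Then
$\| p x^* b x p - p \| < \frac{1}{2}$. So every state of $B$ which extends $\varphi$ is at least
$\frac{1}{2}$ on $x^* b x$. By the Hahn--Banach theorem, the least value of such an extension on
$x^* b x$ is $\sup \{ \varphi (s) \colon s = s^* \in A, \ s \leq x^* b x \}$. Choose such an $s$ with
$\varphi (s) > 0$. By~(F1), we can take $c = s_+$.
\end{proof}

\begin{thm}\label{T:cmp}
Let $A$ be a unital pure C*-algebra with comparison by traces, and let $\alpha$ be a minimal action of a
discrete group $G$ on $A$. Suppose that $G$ is exact, or that $A$ has no invariant tracial state. Then
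$C^*_{\red} (G, A, \alpha)$ has comparison by traces.
\end{thm}

\begin{proof}
Let $a, b \in (B \otimes \cK)_+$, with $b$ full, satisfy $d_{\tau} (a) < d_{\tau} (b)$ for all
$\tau \in T (B)$. By~(F2), we may pass to cutdowns of $a$ and $b$, which are equivalent to elements of some
$M_n (B)$. Replacing $A$ by $M_n (A)$, we may assume $a, b \in B$.

If $T (A)^G = \varnothing$, take $c$ from Lemma~\ref{L:fill}. Proposition~\ref{P:dyn} gives
$a \precsim 1 \precsim c \precsim b$.

Otherwise, fix $\ep > 0$ and put $a_0 = (a - \ep)_+$. By~(F2) there is $\eta \in (0, 1)$ with
$d_{\tau} (a_0) + \eta < d_{\tau} (b)$ on $T (B)$. Lemma~\ref{L:rank}(2), applied to $\eta \cdot 1$, gives a
positive contraction $q \in A$ with $\eta / 2 \leq \tau (q) \leq d_{\tau} (q) \leq \eta$ on $T (A)$. Put
$\theta = \min (\ep, \eta / 8)$.

Apply Proposition~\ref{P:up} and Lemma~\ref{L:down}, with $M_2 (A)$ in place of $A$, to $a_0 \oplus q$ and
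$b \oplus 0$. A positive $2 \times 2$ matrix is dominated by twice its diagonal. So we obtain
$x \in M_2 (B)$ and $c_1, c_2 \in A_+$ such that
\[
a_0 \oplus q \leq x^* (b \oplus 0) x + (c_1 \oplus c_2) + \theta
\]
and $\tau (c_1), \tau (c_2) < \theta \eta / 8$ on $T (A)^G$. By~(F1),
\[
(a_0 - c_1 - \theta)_+ \oplus (q - c_2 - \theta)_+ \precsim b.
\]
For $\tau \in T (A)^G$ we have
\[
d_{\tau} ((c_1 - \theta)_+) \leq \frac{\tau (c_1)}{\theta} < \frac{\eta}{4}
 \leq \tau (q - c_2 - \theta) \leq d_{\tau} ((q - c_2 - \theta)_+).
\]
Proposition~\ref{P:dyn} therefore gives $(c_1 - \theta)_+ \precsim (q - c_2 - \theta)_+$ in $B$. Using (F1)
once more,
\[
(a - 3 \ep)_+ \precsim (a_0 - 2 \theta)_+
 \precsim (a_0 - c_1 - \theta)_+ \oplus (c_1 - \theta)_+ \precsim b.
\]
Since $\ep$ is arbitrary, $a \precsim b$.
\end{proof}

\section{Pureness and stable rank of crossed products}\label{S:sr}

To pass from comparison to stable rank one, we use Theorem~1.1 of Lin~\cite{Ln}. Its unital case reads as
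follows. Let $D$ be an infinite dimensional simple unital C*-algebra which is not purely infinite and has
strict comparison by $2$-quasitraces. Suppose that every supremum of an increasing sequence of strictly
positive continuous affine functions on the normalized $2$-quasitraces is the rank of an element of
$\Cu (D)$. Then $D$ has stable rank one.

We therefore need to realize ranks in $B$. For simple $B$ one could use~\cite{Th}, but
Theorem~\ref{T:clt} gives a direct proof.

\begin{lem}\label{L:rankB}
Suppose $T (A)^G \neq \varnothing$. For every positive contraction $y \in B$ and every $\ep > 0$, there is
$b \in B_+$ with $| d_{\tau} (b) - \tau (y) | < \ep$ for all $\tau \in T (B)$.
\end{lem}

\begin{proof}
Let $\delta > 0$. Choose strictly positive $g_1, \ldots, g_r \in C ([0, 1])$ and $\lambda_j \in [0, 1]$ with
$\sum_j g_j^2 = 1$ and $\sum_j g_j (t)^2 (t - \lambda_j)^2 \leq \delta^2$. The packets
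$w_j = z_j = g_j (y)$ form a balanced system with $m = n = 1$. Apply Theorem~\ref{T:clt} with $y \in B_0$,
and put $x' = \sum_j \lambda_j w_j s_j w_j$. Part~(3) of that theorem gives
\[
\| x y - x' \|_{2, \tau}^2 = \| y x - x' \|_{2, \tau}^2
 = \sum_j \tau \big( w_j^2 (y - \lambda_j)^2 \big) \leq \delta^2.
\]
Since $\| x \| \leq 2$, we get $\| [\xi, y] \|_2 \leq 8 \delta$.

Let $\mu$ be the image of the measure $\pi^{- 1} (1 - \cos \vartheta) \, d \vartheta$ on $[0, \pi]$ under
$\vartheta \mapsto 2 \cos \vartheta$. Since $\Phi_k (2 \cos \vartheta) = \sin ((k + 1) \vartheta) / \sin \vartheta$,
we have $\int \Phi_k \, d \mu = (- 1)^k$. So parts (1) and~(2) give
$\tau (y^i f (\xi)) = \tau (y^i) \int f \, d \mu$ for $f \in C ([- 2, 2])$. The distribution function $F$ of
$\mu$ is continuous, and $s = F (\xi)$ satisfies $\tau (y^i s^j) = \tau (y^i) / (j + 1)$. Polynomial
approximation of $F$ shows that $\| [s, y] \|_2 \to 0$ as $\delta \to 0$.

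Taking suitable coordinates of representatives, we obtain positive contractions $e_k \in B$ such that,
uniformly in $\tau \in T (B)$,
\[
\| [e_k, y] \|_{2, \tau} \to 0 \quad \text{and} \quad
\tau (y^i e_k^j) \to \frac{\tau (y^i)}{j + 1} \qquad (i, j \geq 0).
\]
Hence $\tau (f (y - e_k)) \to \int_0^1 \tau (f (y - t)) \, d t$ uniformly, first for polynomials $f$ and then
for continuous~$f$. Choose continuous functions $0 \leq f' \leq \chi_{(0, \infty)} \leq f'' \leq 1$ which
agree outside $[- \ep / 2, \ep / 2]$. For both of them, the integral is within $\ep / 2$ of $\tau (y)$. So
$b = (y - e_k)_+$ works for large~$k$.
\end{proof}

\begin{thm}\label{T:main}
Let $A$ be a unital pure C*-algebra whose normalized $2$-quasitraces are traces. Let $\alpha$ be an action of
an exact discrete group $G$ on $A$ such that $B = C^*_{\red} (G, A, \alpha)$ is simple. Then $B$ is pure and
has comparison by traces. Moreover:
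\begin{itemize}
\item[(1)] If $A$ has an invariant tracial state, then $B$ has stable rank one, and the order on projections
over $B$ is determined by traces.
\item[(2)] If $A$ has no invariant tracial state, then $B$ is purely infinite. In this case exactness is not
needed.
\end{itemize}
\end{thm}

\begin{proof}
The action is minimal, so $B$ has comparison by traces by Theorem~\ref{T:cmp}. Every nonzero element of
$\Cu (B)$ is full. In case~(2) it follows that $\Cu (B) = \{ 0, \infty \}$, so $B$ is purely infinite and pure.

Consider case~(1). The statement about projections is a special case of comparison by traces. By
Lemma~\ref{L:rankB}, every strictly positive function in $\Aff (T (B))$ is a uniform limit of ranks.

Let $0 \neq x' \ll x$ in $\Cu (B)$. If $(k + 1) x \leq k y$, then $(k + 1) x' \leq k y'$ for some $y' \ll y$.
The ranks of $y'$ are finite and nonzero, so $x' \leq y'$. This proves almost unperforation. Next, there is a
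strictly positive $F \in \Aff (T (B))$ with $d_{\tau} (x') \leq F (\tau) \leq d_{\tau} (x)$. Choose $z$ with
rank strictly between $F / (k + 1)$ and $F / k$. Then $k z \leq x$ and $x' \leq (k + 1) z$. Thus $B$ is pure.

Finally, let $(F_n)$ be an increasing sequence of strictly positive functions in $\Aff (T (B))$. Replacing
$F_n$ by $\frac{n}{n + 1} F_n$, we may assume that it is strictly increasing. Choose $x_n$ with rank strictly
between $F_n$ and $F_{n + 1}$. The $x_n$ increase, and $\sup_n x_n$ has rank $\sup_n F_n$. All normalized
$2$-quasitraces on $B$ are traces by Theorem~3.6 of~\cite{NR}. So Lin's theorem shows that $B$ has stable rank
one.
\end{proof}

\section{Real rank zero}\label{S:rr}

Purely infinite simple algebras have real rank zero, so we consider only case~(1) of Theorem~\ref{T:main}. The
first part of the next proof follows R{\o}rdam's argument for $\mathcal{Z}$-stable algebras in Section~7
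of~\cite{Ro2}.

\begin{thm}\label{T:rr}
Assume the hypotheses of Theorem~\ref{T:main}, and assume $T (A)^G \neq \varnothing$.
\begin{itemize}
\item[(1)] The algebra $B$ has real rank zero if and only if $K_0 (B)$ has dense image in $\Aff (T (B))$.
\item[(2)] If $A$ has real rank zero and the restriction map $T (B) \to T (A)$ is injective, then $B$ has real
rank zero.
\item[(3)] If $G$ is torsion free abelian and $B$ has real rank zero, then the restriction map is injective.
\end{itemize}
\end{thm}

\begin{proof}
(1) If $B$ has real rank zero, then each rank is an increasing limit of ranks of projections. Density follows
from Lemma~\ref{L:rankB} and compactness.

Conversely, let $a \in B_+$, put $D = \overline{a B a}$, and let $\ep > 0$. By Theorem~2.6 of~\cite{BP}, it
suffices to find a projection in $D$ which acts as a unit on $(a - 2 \ep)_+$. If the spectrum of $a$ omits a
point of $(0, 2 \ep)$, use a spectral projection. Otherwise $\tau (f_{\ep} (a)) < \tau (f_{\ep / 4} (a))$ for all
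$\tau$, and some element of $K_0 (B)$ has image strictly between these two functions.

By comparison, this element is the class of a projection $q$, and $(a - \ep)_+ \precsim q \precsim a$. We may
assume $q \in D$. As $D$ has stable rank one, Proposition~2.4 of~\cite{Ro1} gives a unitary $v$ in its
unitization with $v (a - 2 \ep)_+ v^* \in q D q$. The projection $v^* q v$ is as required.

(2) Let $p \in A$ be a projection. Almost divisibility and real rank zero give, for each $k$, a projection $q$
with $k [q] \leq [p] \leq (k + 1) [q]$. So the closure of the image of $K_0 (B)$ contains all real multiples of
$\tau \mapsto \tau (p)$. The span of these functions contains the constants and, by hypothesis, separates the
points of $T (B)$. It is therefore dense in $\Aff (T (B))$, and (1) applies.

(3) The dual group of $G$ is connected. So a tracial state $\tau$ on $B$ agrees on projections with all its
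translates under the dual action. By real rank zero it equals them. Averaging gives $\tau = \tau \circ E$.
\end{proof}

We now specialize to the algebras of~\cite{OP}. An action is \emph{outer} if $\alpha_g$ is not inner for
$g \neq 1$.

\begin{cor}\label{C:OP}
Let $A$ be an infinite dimensional simple unital C*-algebra with real rank zero, over which the order on
projections is determined by traces. Let $\alpha$ be an action of an exact discrete group $G$ with an invariant
tracial state. (One exists if $G$ is amenable.) Suppose that $\alpha$ is outer or that $C^*_{\red} (G)$ is simple.
Then $B$ has stable rank one, and the order on projections over $B$ is determined by traces. Moreover, $B$ has
real rank zero in each of the following cases.
\begin{itemize}
\item[(1)] $C^*_{\red} (G)$ is simple.
\item[(2)] For all $\tau \in T (A)^G$ and $g \neq 1$, the extension of $\alpha_g$ to $\pi_{\tau} (A)''$ is properly
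outer.
\item[(3)] $G = \Z$ and the generator has the tracial Rokhlin property. (Outerness is then automatic, by
Lemma~1.13 of~\cite{OP}.)
\end{itemize}
\end{cor}

\begin{proof}
The algebra $B$ is simple by Theorem~3.1 of~\cite{Ks1} or Theorem~1.8 of~\cite{BKKO}. By Lemma~\ref{L:OPpure},
Theorems \ref{T:main} and~\ref{T:rr} apply. It remains to show in each case that $\sigma (a u_g) = 0$ for
$\sigma \in T (B)$, $a \in A$, and $g \neq 1$.

In case~(1) this is proved in~\cite{BK}. In case~(2), the image $m$ of $u_g$ under the trace preserving expectation
onto $\pi_{\sigma} (A)''$ satisfies $m a = \alpha_g (a) m$ for all $a$. So $m = 0$.

In case~(3), let $u = u_1$, let $k > 0$, and assume $\| a \| \leq 1$. For $n \geq k$, Lemma~1.4 of~\cite{OP} gives a
tower $e_0, \ldots, e_n$ which approximately commutes with $a$ and whose complement has arbitrarily small trace.
For $j \leq n - k$, the element $e_j a u^k e_j$ is arbitrarily close to $a e_j e_{j + k} u^k = 0$. The other $k$
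levels have total trace at most $k / (n + 1)$, since $\sigma |_A$ is invariant. Thus
$| \sigma (a u^k) | \leq k / (n + 1)$ for all $n \geq k$.
\end{proof}

\section{Examples}\label{S:ex}

We close with examples which show the range of the results, and with a comment on the remaining hypothesis on the
group.

\begin{exa}
Let $A$ be any factor of type~II$_1$, regarded as a C*-algebra, and let $\alpha$ be an outer action of an exact
group. By Corollary~\ref{C:OP}(2), the reduced C*~crossed product has all three properties considered
in~\cite{OP}. If $A$ does not have property~$\Gamma$, then no automorphism of $A$ has the tracial Rokhlin
property. Indeed, towers with two levels would give a central sequence of projections with traces tending
to~$\frac{1}{2}$.
\end{exa}

\begin{exa}
Let $D$ be a simple unital exact pure C*-algebra, such as $C^*_{\red} (F_n)$ for $n \geq 2$ (see the introduction
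of~\cite{ABMPS}). Theorem~\ref{T:main} applies to every outer action of an exact group on $D$. There is no need to
tensor with a UHF algebra, as is done in Example~6.4 of~\cite{OP}.

For a compact metric space $Y$, the algebra $C (Y, D)$ is exact, and it is pure by~\cite{SV}. If an action of an
exact group on $C (Y, D)$ lies over a free minimal action on $Y$, then the reduced crossed product is simple
by~\cite{AS}. It is therefore pure. For the group $\Z$, this was proved in~\cite{ABMPS}.
\end{exa}

\begin{exa}
Outerness does not imply real rank zero; compare~\cite{Ks2}. Let $A = \bigotimes_{k \geq 1} M_{2^k}$ and
$\alpha = \bigotimes_k \Ad (v_k)$, where $v_k = \mathrm{diag} (1, \ldots, 1, \lambda)$ and $\lambda$ is a fixed number
of modulus one which is not a root of unity. For $n \neq 0$, the norms $\| \Ad (v_k^n) - \mathrm{id} \|$ do not tend
to zero, so $\alpha^n$ is outer. Since $\sum_k \| v_k - 1 \|_2 < \infty$, the product of the $v_k$ converges in the
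tracial representation to a unitary which implements $\alpha$. This gives a tracial state $\sigma$ on the crossed
product with $\sigma (u_1) = \prod_k \mathrm{tr} (v_k) \neq 0$. By Theorem~\ref{T:rr}(3), the real rank is not zero.
\end{exa}

\begin{rmk}\label{R:exact}
We do not know whether Theorem~\ref{T:cmp} and Theorem~\ref{T:main}(1) hold for nonexact groups. Consider the
trivial action of $G$ on a UHF algebra. By Theorem~3.6 of~\cite{NR}, the conclusion of Theorem~\ref{T:cmp} for this
action implies that every normalized $2$-quasitrace on $C^*_{\red} (G)$ is a trace. So removing exactness from that
theorem would extend Haagerup's theorem~\cite{Hg} to all reduced group C*-algebras. For general C*-algebras, a
counterexample to the corresponding statement is given in~\cite{OA2}.
\end{rmk}

\end{document}
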